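\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fl}[1]{\lVert#1\rVert_{\mathrm{fl}}}
\newcommand{\fro}[1]{\lVert#1\rVert_{F}}

\title{Low-Degree Lower Bounds for Certifying\\ Entanglement in Random States}
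\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of certifying that a random mixed state on $\C^d\otimes\C^d$ is entangled. A state induced by an environment of dimension $s$ is typically entangled for $s$ up to order $d^3$ \cite{ASY14}, but the standard criteria are only known to detect this for $s=O(d^2)$.

We prove that a polynomial gap is unavoidable for all low-degree polynomial witnesses. For $s\ge d^{5/2+\gamma}$, we give a distribution on separable states whose first $d^{\Omega(\gamma)}$ moments are \emph{exactly} those of the random state, and we show that every witness of degree $d^{\Omega(\gamma)}$ succeeds with probability $o(1)$. For certifying the distance from separability within a constant factor, we determine the threshold: it is $s=d^{2+o(1)}$ at degree $d^{o(1)}$. The bounds are unconditional, and assume neither convexity nor symmetry of the witness.

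Our main tool is a dimension-free theorem on quiet planting. If all flattenings of the higher cumulants of an isotropic random vector have small operator norm, then a small multilinear correction turns a sum of independent copies into a vector with exactly Gaussian low-order moments. As a further application, we obtain a quiet planted distribution for order-$3$ tensors of approximate rank $n^{3/2+\gamma}$, matching the known refutation algorithm.
\end{abstract}

\tableofcontents

\section{Introduction}
A state on $\C^d\otimes\C^d$ is a positive semidefinite matrix of trace one. It is \emph{separable} if it is a convex combination of product states, and \emph{entangled} otherwise. Telling the two apart is a basic task in quantum information, and it is NP-hard in the worst case \cite{Gur03}.

The standard average-case model is the random induced state, obtained by tracing out an $s$-dimensional environment from a uniformly random pure state. Aubrun, Szarek and Ye \cite{ASY14} showed that this state is entangled with high probability for $s\le cd^3$, and separable with high probability for $s\ge Cd^3\log^2d$. The known certificates stop much earlier. The partial transpose criterion works up to $s=4d^2$ \cite{Aub12}. The ranges established for realignment \cite{AN12} and for each fixed level of the extendibility hierarchy \cite{Lan16} are also of order $d^2$. Recently, Lancien and McShane \cite{LM26} found thresholds of order $d^2$ for the moment-based partial transpose criteria, and drew attention to this common scale.

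Each of these results concerns one particular test. A much larger class is that of \emph{polynomial witnesses}, which are polynomials in the entries of the state that are nonnegative on all separable states. Equivalently, they are observables on several copies of the state. They can be nonconvex, and even the basis-independent ones detect every entangled state if the degree is unrestricted \cite{FBR+26}. Can a witness of low degree reach the true threshold $d^3$? To our knowledge this was open even for constant degree. We answer it in the negative, in two forms.
\begin{enumerate}
\item \textbf{A Gap for Detection.} No witness of degree $d^{o(1)}$ detects entanglement beyond $s=d^{5/2+o(1)}$.
\item \textbf{The Threshold for Distance.} No polynomial of degree $d^{o(1)}$ certifies a constant fraction of the true distance from separability beyond $s=d^{2+o(1)}$. This exponent is optimal.
\end{enumerate}

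\subsection{Our Models and Results}
\begin{definition}[Random Induced State]
Let $G$ be a $d^2\times s$ matrix of independent standard complex Gaussians, and let $W=GG^*$. The distribution $\mu(d,s)$ is the law of $\rho=W/\Tr W$.
\end{definition}

\begin{definition}[Distance and Witnesses]
Let $\Sep$ be the set of separable states. For a state $\tau$ and $\delta\ge0$, let
\[
\dist(\tau)=d\cdot\min_{\sigma\in\Sep}\fro{\tau-\sigma},\qquad \Sep_\delta=\{\text{states }\tau:\dist(\tau)\le\delta\}.
\]
A \emph{$\delta$-witness} is a real polynomial $f$ on Hermitian matrices with $f\ge0$ on $\Sep_\delta$. Thus $f(\tau)<0$ certifies that $\dist(\tau)>\delta$. An \emph{entanglement witness} is a $0$-witness.
\end{definition}

With this normalization, $\dist$ is an upper bound on the trace-norm distance to $\Sep$. Throughout, $C$ and $c$ denote positive absolute constants, and logarithms are to base two.

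\begin{theorem}[Detection]\label{thm:detect}
There is a constant $C$ such that the following holds. Let $d\ge2$, $D\ge1$ and $0<\varepsilon\le1/2$, and let $\rho\sim\mu(d,s)$ with
\[
(D\log d/\varepsilon)^C\,d^{5/2}\le s\le d^3 .
\]
\begin{itemize}
\item \textbf{Moments.} There is a random separable state $\sigma$ with $\E[\sigma^{\otimes D}]=\E[\rho^{\otimes D}]$.
\item \textbf{Witnesses.} Every entanglement witness $f$ of degree at most $D$ has $\Prob[f(\rho)<0]\le\varepsilon$.
\end{itemize}
\end{theorem}

\begin{theorem}[Distance]\label{thm:distance}
There is a constant $C$ such that the following holds. Let $d\ge2$, $D\ge1$ and $0<\varepsilon\le1/2$, and let $\rho\sim\mu(d,s)$ with
\[
(D/\varepsilon)^C\,d^{2}\le s\le d^3,\qquad\text{and set}\qquad \delta=(D/\varepsilon)^C\,\frac{d^2}{s}.
\]
\begin{itemize}
\item \textbf{Moments.} There is a random state $\sigma\in\Sep_\delta$ with $\E[\sigma^{\otimes D}]=\E[\rho^{\otimes D}]$.
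\item \textbf{Witnesses.} Every $\delta$-witness $f$ of degree at most $D$ has $\Prob[f(\rho)<0]\le\varepsilon$.
\end{itemize}
\end{theorem}

\begin{remark}
For $d^2\le s=o(d^3)$, the true distance is $(1+o(1))\,d/\sqrt s$ with high probability. Theorem~\ref{thm:distance} says that low-degree polynomials certify at most about the \emph{square} of this number. In particular, they cannot certify a constant fraction of it once $s\gg (2D)^{O(1)}d^2$. At $s=d^2$, a polynomial of constant degree does certify a constant fraction. Appendix~\ref{app:upper} proves this, and also computes the true distance.
\end{remark}

\begin{remark}
We do not determine the threshold for detection alone. Its exponent lies between $2$ and $5/2$.
\end{remark}

Both theorems come from a general method for constructing quiet planted distributions. A \emph{flattening} of a tensor is the matrix obtained by splitting its indices into two nonempty groups.

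\begin{theorem}[Informal Version of Theorem~\ref{thm:repair}]
Let $X$ be an isotropic random vector in any dimension. Suppose that for $3\le b\le K$, every flattening of its $b$-th cumulant has operator norm at most $\eta^{b-2}$, where $\eta\le K^{-12}$. Then a normalized sum of fewer than $K^2$ copies of $X$ has a perturbation of relative size $K^8\eta$ whose first $K$ moments are exactly Gaussian.
\end{theorem}

As an application, we consider refuting the existence of a low-rank approximation to a random tensor. Let $\cK(r,\delta)$ be the set of tensors in $(\R^n)^{\otimes3}$ of the form
\[
\sum_{i=1}^r x_i\otimes y_i\otimes z_i+F,\qquad\text{where}\quad \sum_{i=1}^r\norm{x_i}\norm{y_i}\norm{z_i}\le3\sqrt{rn^3},\quad \fro F\le\delta n^{3/2}.
\]
The scale $\sqrt{rn^3}$ is that of $r$ orthogonal terms of equal norm whose sum has norm $n^{3/2}$.

\begin{theorem}[Order-$3$ Tensors]\label{thm:tensor}
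There is a constant $C$ such that the following holds. Let $D\ge1$, $0<\varepsilon\le1/2$ and $(D/\varepsilon)^Cn^{3/2}\le r\le n^2$, and set $\delta=(D/\varepsilon)^Cn^{3/4}/\sqrt r$. Let $T$ have independent standard Gaussian entries. Every polynomial $f$ of degree at most $D$ that is nonnegative on $\cK(r,\delta)$ has $\Prob[f(T)<0]\le\varepsilon$.
\end{theorem}

The injective norm of $T$ is $O(\sqrt n)$ with high probability, and taking the inner product with $T$ shows that $T\notin\cK(r,1/2)$ for $r\le cn^2$. The efficient certificate of \cite{HSS15} bounds the injective norm by $\widetilde O(n^{3/4})$, and so refutes membership for $r\le n^{3/2}/\mathrm{polylog}(n)$. Theorem~\ref{thm:tensor} matches this exponent.

\subsection{Motivation and Related Works}
\paragraph{Polynomial Entanglement Criteria.}
Low-degree polynomials in a state can be estimated without tomography, which has motivated many moment-based criteria \cite{EKH+20,LM26}. The work \cite{MGN26} asks for the best criterion based on a given finite set of trace invariants, and \cite{FBR+26} constructs a complete family of invariant witnesses. Our bounds hold even if the witness is evaluated exactly. They therefore do not follow from bounds on the number of copies needed to distinguish two ensembles.

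\paragraph{Lower Bounds for Entanglement Detection.}
Worst-case lower bounds are known for families of positive maps \cite{AS17} and for semidefinite relaxations \cite{HNW19}. These concern convex approximations of $\Sep$. The set $\{f\ge0\}$ accepted by a polynomial witness need not be convex.

\paragraph{Quiet Planting.}
Showing hardness of refutation by exhibiting a planted distribution that fools low-degree polynomials goes back to \cite{BKW20}, and was formalized in \cite{KVWX23}. Known general methods for cancelling low-degree statistics use mixing \cite{AGM03} or reweighting \cite{NR25}, and start from a distribution that is already nearly quiet. Our starting distribution is easy to detect, and we move its samples instead. This is in the spirit of the Cornish--Fisher expansion \cite{CF38}. Flattening norms play a similar role in matrix chaos inequalities \cite{BLNvH25}. To pass from moments to signs we use the generator of \cite{Kan11,KM22}. Techniques from this line of work were used for testing lower bounds in \cite{DKLP25}.

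\paragraph{Tensor Decomposition.}
Random order-$3$ tensors can be decomposed efficiently up to rank $n^{3/2}/\mathrm{polylog}(n)$ \cite{MSS16}. Wein \cite{Wei23} proved a matching low-degree lower bound for recovering a component, by an argument that avoids testing against a Gaussian tensor. Theorem~\ref{thm:tensor} treats the refutation problem. Cumulants of invariant random tensors are studied in \cite{CGL20,KMW24}.

\section{Technical Overview}
After centering and scaling, a random induced state is close to a Gaussian Hermitian matrix. The main task is thus to find a matrix with Gaussian moments that is close to a short sum of product states. This section is informal. We write $\eta\approx d/\sqrt s$.

\paragraph{Failure of the Natural Planting.}
A mixture of $s$ independent random product vectors is detected at degree two, because its marginals fluctuate too much. We can fix this by mixing about $s/d$ independent states of the form $\frac1d\sum_a x_ax_a^*\otimes y_ay_a^*$, where $(x_a)$ and $(y_a)$ are random orthonormal bases. However, the normalized $b$-th cumulant of this mixture still has Frobenius norm about $d^2\eta^{b-2}$. For $b=3$ this is large throughout the entangled range.

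\paragraph{From Frobenius Norms to Flattening Norms.}
The Frobenius norm measures how visible a cumulant is. The cost of removing it is governed by its flattenings, which can be much smaller. Let $X_1,\dots,X_{k-1}$ be independent and isotropic, and let $A$ be a symmetric tensor of order $k$. Adding $A[X_1,\dots,X_{k-1}]$ to $\sum_iX_i$ changes the $k$-th cumulant by $k!\,A$, plus a sum of other tensor networks. Because the inputs are independent, no copy of $A$ is contracted with itself. This lets us bound each network by a product of flattening norms, with no dependence on the dimension. Brouwer's theorem then gives tensors $A$ that cancel the unwanted cumulants of all orders up to $K$ simultaneously.

\paragraph{Bounding the Flattenings by Symmetry.}
Each flattening commutes with the local unitary group, so its singular values have high multiplicity. The only relevant representations of dimension $o(d^4)$ are the trivial one and the two adjoint ones. The orthonormal bases make the contribution of these three negligible. On all the others we gain a factor $d^2$ over the Frobenius norm, which gives the bound $\eta^{b-2}$.

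\paragraph{Absorbing the Correction.}
The correction has relative size $\eta$, and the state itself is at distance about $\eta$ from the maximally mixed state. This gives the distance $\eta^2$ in Theorem~\ref{thm:distance}. The $d\times d$ blocks of the correction also have operator norms like those of a Gaussian matrix. For $s\gg d^{5/2}$ the correction can therefore be absorbed into the maximally mixed state without creating entanglement.

\section{Technical Preliminaries}
\subsection{Cumulants and Tensor Networks}
Let $\cE$ be a finite-dimensional real Euclidean space. For $A\in\cE^{\otimes b}$ with $b\ge2$, let $\fl A$ be the largest operator norm of a flattening of $A$. The operator norm of a matrix is written $\norm\cdot$.

The $b$-th cumulant of a random vector $X\in\cE$ is the symmetric tensor $\kappa_b(X)$ determined by
\[
\E[X^{\otimes b}]=\sum_\pi\bigotimes_{B\in\pi}\kappa_{|B|}(X),
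\]
where $\pi$ ranges over the partitions of $[b]$. Cumulants add over independent summands. We call $X$ \emph{isotropic} if it has mean zero and covariance $I$. We call it \emph{$K$-matching} if its moments of order at most $K$ are those of the standard Gaussian on $\cE$. Equivalently, it is isotropic and $\kappa_3,\dots,\kappa_K$ vanish.

\begin{fact}[Cumulants of Products, \cite{LS59}]\label{fact:LS}
Consider $b$ products of scalar random variables. Their joint cumulant is a sum over those partitions of the set of all factors whose blocks connect the $b$ products. Each partition contributes the product of the joint cumulants of its blocks.
\end{fact}

\begin{fact}[$st$-Numbering, \cite{LEC67}]\label{fact:st}
For any edge of a $2$-connected graph, the vertices can be ordered so that the ends of this edge come first and last, and every other vertex has both an earlier and a later neighbor.
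\end{fact}

A \emph{network} is a finite family of tensors of order at least two, called nodes, in which some legs are contracted in pairs with legs of other nodes. The remaining legs are \emph{open}. The proof of the next lemma follows the input--output method of Mingo and Speicher \cite{MS12}.

\begin{lemma}\label{lem:network}
Consider a connected network with at least two open legs. Suppose that after any one node is deleted, each remaining component contains one of the original open legs. Then the contracted tensor $A$ satisfies $\fl A\le\prod_v\fl{A_v}$, where $A_v$ ranges over the nodes.
\end{lemma}
\begin{proof}
Fix a split of the open legs into two nonempty groups. Attach the groups to two new vertices $\mathsf{in}$ and $\mathsf{out}$, and join these vertices by an auxiliary edge. The resulting graph is $2$-connected. Indeed, deleting a new vertex leaves it connected because the network is connected, and deleting a node leaves it connected by hypothesis.

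Order the vertices by Fact~\ref{fact:st}, from $\mathsf{in}$ to $\mathsf{out}$. View each node as a map from its legs that lead to earlier vertices to its legs that lead to later vertices. This is a flattening of the node. The chosen flattening of $A$ is the composition of these maps, each tensored with an identity.
\end{proof}

We also need a noncommutative Khintchine inequality with dependent coefficients. Its proof is a variant of the creation operator argument of \cite{HP93}.

\begin{lemma}\label{lem:khintchine}
Let $p$ be even, and let $v=(v_i)$ be a centered random vector with $\fl{\kappa_b(v)}\le\theta^b$ for $2\le b\le p$. Let $B_i$ be complex matrices with $m$ rows such that $\norm{\sum_iB_iB_i^*}$ and $\norm{\sum_iB_i^*B_i}$ are at most $\nu^2$. Then $V=\sum_iv_iB_i$ satisfies
\[
\E\Tr(VV^*)^{p/2}\le m\,(p\theta\nu)^p .
\]
In particular, $\norm v$ has $L^p$ norm at most $p\theta\sqrt{\dim\cE}$.
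\end{lemma}
\begin{proof}
Expand $\E[VV^*\cdots VV^*]$ in cumulants. There are at most $p^p$ partitions, and those with a singleton contribute zero. Fix any other partition, and process the $p$ factors from right to left, keeping auxiliary copies of $\cE\otimes\C$.

If the current factor is not the last of its block to be processed, apply $\sum_iB_i\otimes e_i$, which creates an auxiliary copy. If it is the last, and its block has size $b$, first apply $\kappa_b(v)$ as a map from the $b-1$ copies of that block to a single copy. Then apply $\sum_iB_i\otimes e_i^*$, which removes that copy. For a factor $V^*$, use $B_i^*$ in place of $B_i$.

The composition is the term of the fixed partition. Each factor costs at most $\nu$ in norm and each block at most $\theta^b$, so the term has norm at most $(\theta\nu)^p$. Taking the trace proves the bound. The last claim is the case $m=1$ and $B_i=e_i^*$.
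\end{proof}

\subsection{Haar Unitaries and Wishart Matrices}
Let $P_\tau$ be the operator that permutes the factors of $(\C^d)^{\otimes j}$ according to $\tau\in S_j$. A \emph{monotone walk} $w$ of length $|w|=\ell\ge0$ is a sequence of transpositions $(i_1\,k_1),\dots,(i_\ell\,k_\ell)$ with $i_h<k_h$ and $k_1\le\dots\le k_\ell$. We write $P_w$ for the product of the corresponding operators.

\begin{fact}[Weingarten Formula, \cite{CS06,MN13}]\label{fact:wg}
Let $U\in U(d)$ be Haar distributed, let $j\le d$, and let $a,a'\in[d]^j$. Then, with absolute convergence,
\[
\E\big[U^{\otimes j}e_ae_{a'}^*(U^*)^{\otimes j}\big]=d^{-j}\sum_w(-1/d)^{|w|}\sum_{\tau:\,P_\tau e_{a'}=e_a}P_wP_\tau .
\]
\end{fact}

Hermitian matrices carry the Frobenius inner product. In a standard Gaussian Hermitian matrix, the entries below the diagonal are independent standard complex Gaussians.

\begin{fact}[Bartlett Decomposition, \cite{Goo63}]\label{fact:bartlett}
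Let $s\ge d^2$. Let $\Gamma$ be a positive diagonal $d^2\times d^2$ matrix with independent entries $\Gamma_{ii}^2\sim\mathrm{Gamma}(s-i+1,1)$. For a Hermitian matrix $H$ with strictly lower triangular part $L$, put
\[
\Psi(\Gamma,H)=(\Gamma+L)(\Gamma+L)^* .
\]
If $H$ is standard Gaussian and independent of $\Gamma$, then $\Psi(\Gamma,H)$ has the law of $W=GG^*$.
\end{fact}

By rotation invariance of $G$, the variables $\Tr W$ and $W/\Tr W$ are independent.

\subsection{Fooling Polynomial Threshold Functions}
Call a random vector \emph{$K$-quiet} if it has the form $K^{-1/2}(Z_1+\dots+Z_K)$, where the $Z_i$ are independent and $K$-matching. The following is the analysis by Kelley and Meka of Kane's generator \cite{Kan11}, with their parameters set to $L=K$ and $R=\Theta(\log K)$.

\begin{fact}[\cite{KM22}]\label{fact:KM}
There is a constant $C_0\ge1$ with the following property. Let $f$ be a polynomial of degree at most $q$ on $\cE$, where $q\ge1$. Let $0<\varepsilon\le1/2$ and $K\ge(q/\varepsilon)^{C_0}$. If $Z$ is $K$-quiet and $Z'$ is standard Gaussian, then $|\Prob[f(Z)<0]-\Prob[f(Z')<0]|\le\varepsilon$.
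\end{fact}

\section{Exact Moment Matching from Flattening Bounds}
We state the main result of this section. Its constants are not optimized.

\begin{theorem}\label{thm:repair}
Let $K\ge16$ be an integer and let $0<\eta\le K^{-12}$. Let $X\in\cE$ be bounded and isotropic, with $\fl{\kappa_b(X)}\le\eta^{b-2}$ for $3\le b\le K$. Let $M=\binom K2$, and let $S$ be $M^{-1/2}$ times a sum of $M$ independent copies of $X$. Then there is a polynomial function $R$ of these copies, with values in $\cE$ and mean zero, such that
\begin{itemize}
\item $S+R$ is $K$-matching, and
\item $\fl{\kappa_b(R)}\le\theta^b$ for $2\le b\le K$, where $\theta=K^8\eta$.
\end{itemize}
\end{theorem}

\begin{construction}[Multilinear Correction]
Index the copies as $X_{k,i}$ with $2\le k\le K$ and $1\le i<k$. Given symmetric tensors $A_k\in\cE^{\otimes k}$, define
\[
R_k=M^{(k-1)/2}A_k[X_{k,1},\dots,X_{k,k-1}],\qquad Z_k=M^{-1/2}\sum_{i<k}X_{k,i}+R_k .
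\]
The bracket denotes contraction of $k-1$ legs, so $R_k$ is a vector in $\cE$. Let $R=\sum_kR_k$. Then $S+R=\sum_kZ_k$ is a sum of independent centered vectors.
\end{construction}

Put $\gamma=K^{-7}$, and note that $\theta\le K^{-4}$. We look for $A=(A_2,\dots,A_K)$ in the compact convex set
\[
\mathcal B=\{A:\ A_k\text{ is symmetric and }\fl{A_k}\le\gamma\theta^{k-2}\text{ for all }k\}.
\]

\begin{lemma}\label{lem:remainder}
For $2\le b\le K$ we have
\[
\kappa_b(S+R)=\kappa_b(S)+b!\,\big(A_b+\Phi_b(A)\big),
\]
where $\Phi_b$ is a polynomial map with $\fl{\Phi_b(A)}\le\frac12\gamma\theta^{b-2}$ for all $A\in\mathcal B$.
\end{lemma}
\begin{proof}
Fix $k$, and expand $\kappa_b(Z_k)$ by multilinearity. Each of the $b$ slots either is \emph{nonlinear} and holds $R_k$, or is \emph{linear} and holds one vector $M^{-1/2}X_{k,i}$. We call $i$ the color of $X_{k,i}$. Summed over $k$, the terms with no nonlinear slot give $\kappa_b(S)$.

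\emph{The networks.} Suppose that there are $m\ge1$ nonlinear slots, and apply Fact~\ref{fact:LS}. By independence and centering, a partition contributes only if each block has a single color and size at least two. Its contribution is a connected network with $m$ nodes $A_k$ and one node $\kappa_{|B|}(X)$ for each block $B$. Each node $A_k$ has one open leg and one input leg of each color. Each linear slot is an open leg of its block.

A block meets each slot at most once, so its size is at most $b$. It follows also that every block has an open leg or is adjacent to two different nodes $A_k$. Hence Lemma~\ref{lem:network} applies. Finally, by connectedness every block contains an input leg.

\emph{The norm of one network.} Let $g$ be the number of blocks, and define
\[
u=m(k-1)-g,\qquad y=u-(m-1),\qquad x=\sum_B(|B|-2).
\]
The network is connected and has $m+g$ nodes and $m(k-1)$ edges, so $y\ge0$. The blocks have $m(k-1)+b-m$ elements in total. This gives $x=b-mk+2u$, and therefore
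\[
m(k-2)+x=b-2+2y .
\]
The scalar factor of the network is $M^{(mk-b)/2}\le M^u\le K^{2u}$. Including this factor, its flattening norm is at most
\begin{equation}\label{eq:weight}
K^{2u}(\gamma\theta^{k-2})^m\eta^x=\gamma\theta^{b-2}\cdot K^{2u}\gamma^{m-1}\theta^{2y}(\eta/\theta)^x .
\end{equation}

\emph{The number of networks.} Fix $k,m,y,x$, and hence $u$. There are $\binom bm$ choices of the nonlinear slots. The blocks divide the input legs into $g$ groups, so exactly $u$ input legs are not the first of their group. For each such leg, record its color, its slot, and the slot of the first leg of its group. This determines the groups, and there are at most $K^{3u}$ choices.

It remains to assign the linear slots to groups, which also determines their colors. Each group with a single input leg must receive a linear slot. Choose one slot for each such group, in at most $(b-m)!$ ways. At most $x$ linear slots remain, and each has at most $g\le K^2$ choices. So there are at most $b!\,K^{3u+2x}$ networks.

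\emph{Summation.} If $(m,y,x)=(1,0,0)$, then $k=b$ and every input leg is paired with a linear slot. There are exactly $b!$ such networks, and each equals $A_b$. Let $b!\,\Phi_b(A)$ be the sum of all the other networks. By \eqref{eq:weight} and $u=m-1+y$,
\[
\frac{\fl{\Phi_b(A)}}{\gamma\theta^{b-2}}\le K\sum_{(m,y,x)\ne(1,0,0)}(K^5\gamma)^{m-1}(K^5\theta^2)^y(K^2\eta/\theta)^x .
\]
Each of the three ratios is at most $K^{-2}$. The right side is thus at most $K\big((1-K^{-2})^{-3}-1\big)\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Let $c_2=0$, and let $c_b=\kappa_b(S)/b!$ for $b\ge3$. For $b\ge3$ we have $\fl{c_b}\le\eta^{b-2}\le\frac12\gamma\theta^{b-2}$. Cumulants are symmetric, and so $\Phi_b(A)$ is symmetric. By Lemma~\ref{lem:remainder}, the continuous map
\[
A\longmapsto\big(-c_b-\Phi_b(A)\big)_{2\le b\le K}
\]
sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point. At this point, $S+R$ has covariance $I$ and its cumulants of orders $3,\dots,K$ vanish. So it is $K$-matching.

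We next improve the bound on $A_2$. Let $\widehat A_k:\cE^{\otimes(k-1)}\to\cE$ be the flattening of $A_k$. The equation $\kappa_2(S+R)=I$ reads
\[
2A_2+\sum_{k=2}^KM^{k-1}\widehat A_k\widehat A_k^{\top}=0 .
\]
Since $M\norm{A_2}\le1$, we get $\norm{A_2}\le\sum_{k\ge3}M^{k-1}\gamma^2\theta^{2k-4}\le2M^2\gamma^2\theta^2\le\gamma\theta$. Together with the bounds defining $\mathcal B$, this shows that $K^{2(k-1)}\fl{A_k}\le K^{-3}\theta$ for every $k$.

The cumulant $\kappa_b(R_k)$ is the sum of the networks with $m=b$. There are at most $K^{b(k-1)}$ of them, since each is given by one partition of $[b]$ for each color. By Lemma~\ref{lem:network}, each has flattening norm at most $(K^{k-1}\fl{A_k})^b$. Summing over $k$ gives $\fl{\kappa_b(R)}\le K(K^{-3}\theta)^b\le\theta^b$.
\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:sums}
Let $K\ge16$ and $\Lambda\ge1$. Let $Y$ be bounded and isotropic, with $\fl{\kappa_b(Y)}\le\Lambda^{b-2}$ for $3\le b\le K$. For every real $N_0\ge K^{28}\Lambda^2$ there are random vectors $S$ and $R$ such that
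\begin{itemize}
\item $S=N^{-1/2}(Y_1+\dots+Y_N)$ for some $N\le N_0$, where the $Y_i$ are copies of $Y$,
\item $S+R$ is $K$-quiet, and
\item $R$ is centered, and $\fl{\kappa_b(R)}\le(K^{10}\Lambda/\sqrt{N_0})^b$ for $2\le b\le K$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $t=\lfloor N_0/K^3\rfloor\ge N_0/K^4$, and let $X$ be $t^{-1/2}$ times a sum of $t$ independent copies of $Y$. Then $\kappa_b(X)=t^{1-b/2}\kappa_b(Y)$, so Theorem~\ref{thm:repair} applies with $\eta=K^2\Lambda/\sqrt{N_0}\le K^{-12}$. Take $K$ independent copies of the resulting pair $(S,R)$, add them, and divide by $\sqrt K$. This does not increase the cumulant bounds, and it uses $N=KMt\le N_0$ copies of $Y$.
\end{proof}

\section{Flattening Bounds for Random Correlated Bases}
In this section and the next, $\cE$ is the real span of the products $A\otimes B$ of traceless Hermitian $d\times d$ matrices. It has dimension $(d^2-1)^2$, and it is irreducible under conjugation by $U(d)\times U(d)$. Let $(x_a)$ and $(y_a)$ be the columns of two independent Haar unitaries. Define
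\begin{equation}\label{eq:atom}
Y=\alpha\Big(\sum_{a=1}^dx_ax_a^*\otimes y_ay_a^*-\frac Id\Big),\qquad \alpha=\frac{d^2-1}{\sqrt{d-1}}\le2d^{3/2}.
\end{equation}
The expression in parentheses equals $\sum_a(x_ax_a^*-I/d)\otimes(y_ay_a^*-I/d)$ and has squared Frobenius norm $d-1$. So $Y\in\cE$ and $\fro Y^2=\dim\cE$. By irreducibility, $Y$ is isotropic.

\begin{proposition}\label{prop:atom}
If $K\ge16$ and $d\ge2K^2$, then $\fl{\kappa_b(Y)}\le(K^{17}\sqrt d)^{b-2}$ for $3\le b\le K$.
\end{proposition}

\subsection{Reducing Flattening Norms to Frobenius Norms}
\begin{lemma}\label{lem:orbit}
Let a compact group $\cG$ act orthogonally on a Euclidean space $\mathcal V$. Let $Y$ be isotropic and uniformly distributed on the orbit of $y_0$. Suppose that every nontrivial complex irreducible representation that occurs in some $(\mathcal V\otimes\C)^{\otimes j}$ with $j\le K$, and has a nonzero vector fixed by the stabilizer of $y_0$, has dimension at least $\Delta$. If $\lambda\ge2\sqrt K$ and
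\[
\fro{\kappa_b(Y)}\le\sqrt\Delta\,\lambda^{b-2}\qquad(3\le b\le K),
\]
then $\fl{\kappa_b(Y)}\le b!\,\lambda^{b-2}\le(K^2\lambda)^{b-2}$ for $3\le b\le K$.
\end{lemma}
\begin{proof}
We prove the bound $b!\,\lambda^{b-2}$ by induction. It holds for $b=2$. Fix $b=j+j'\ge3$ with $j,j'\ge1$, and view $\kappa_b=\kappa_b(Y)$ as a map into $(\mathcal V\otimes\C)^{\otimes j}$. Let $\Pi$ be the orthogonal projection onto the isotypic components whose irreducible representation has dimension less than $\Delta$.

The map $(I-\Pi)\kappa_b$ is equivariant, so each of its nonzero singular values has multiplicity at least $\Delta$. Hence $\norm{(I-\Pi)\kappa_b}\le\lambda^{b-2}$.

To treat $\Pi\kappa_b$, let $\psi(w)=\log\E e^{\langle w,Y\rangle}$. Let $h_j(y)\in\mathcal V^{\otimes j}$ be the $j$-th derivative of $w\mapsto e^{\langle w,y\rangle-\psi(w)}$ at $w=0$. The map $h_j$ is equivariant, and $\E h_j(Y)=0$. So $h_j(y_0)$ is fixed by the stabilizer, and its component in the trivial representation is zero. The hypothesis now gives $\Pi h_j(Y)=0$. On the other hand,
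\[
\E\big[e^{\langle w,Y\rangle-\psi(w)}e^{\langle w',Y\rangle-\psi(w')}\big]=e^{\psi(w+w')-\psi(w)-\psi(w')}.
\]
Comparing coefficients gives $\E[h_j(Y)\otimes h_{j'}(Y)]=\sum_\pi\bigotimes_{B\in\pi}\kappa_{|B|}$, where $\pi$ ranges over the partitions all of whose blocks meet both sides of the flattening. The left side is annihilated by $\Pi$. Isolating the partition with one block, we obtain
\[
\norm{\Pi\kappa_b}\le\sum_{|\pi|\ge2}\prod_{B\in\pi}\fl{\kappa_{|B|}}\le\sum_{q\ge2}b!\,b^{q-1}\lambda^{b-2q}\le\tfrac13\,b!\,\lambda^{b-2}.
\]
Here we used the induction hypothesis, and the fact that the sum of $\prod_B|B|!$ over partitions into $q$ blocks is at most $b!\binom{b-1}{q-1}$. Adding the two bounds completes the induction.
\end{proof}

\begin{lemma}\label{lem:dimension}
Let $d\ge4$. An irreducible representation of $U(d)$ whose highest weight sums to zero is trivial, is the adjoint representation, or has dimension at least $d^4/64$.
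\end{lemma}
\begin{proof}
Let $\nu_1\ge\dots\ge\nu_d$ be the highest weight. Outside the first two cases, its positive entries sum to at least two. Then $\nu_1+\nu_2\ge2$, as one checks separately for $\nu_2$ positive, zero and negative. Likewise $\nu_{d-1}+\nu_d\le-2$. The partial sums of $\nu$ are concave, so $\nu$ dominates $(1,1,0,\dots,0,-1,-1)$. This vector and all its permutations are therefore weights. Their number is $d(d-1)(d-2)(d-3)/4\ge d^4/64$.
\end{proof}

\subsection{Bounding the Frobenius Norms}
The next proof uses the standard principle that cumulants correspond to connected monotone walks; see \cite{CGL20} for the tensor setting.

\begin{lemma}\label{lem:frob}
If $b\ge2$ and $d\ge2b^2$, then the matrix $Y$ in \eqref{eq:atom} satisfies $\fro{\kappa_b(Y/\alpha)}\le b^{4b}d^{1-b}$.
\end{lemma}
\begin{proof}
The shift by $I/d$ does not affect $\kappa_b$, so consider $Y'=\sum_ax_ax_a^*\otimes y_ay_a^*$. Applying Fact~\ref{fact:wg} to both unitaries gives
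\begin{equation}\label{eq:moment}
\E[Y'^{\otimes b}]=d^{-2b}\sum_{\tau,\tau',w,w'}d^{\,c(\tau,\tau')}(-1/d)^{|w|+|w'|}\,P_wP_\tau\otimes P_{w'}P_{\tau'} .
\end{equation}
Here $c(\tau,\tau')$ is the number of orbits on $[b]$ of the group generated by $\tau$ and $\tau'$.

To each term associate the graph on $[b]$ whose edges come from $\tau$, $\tau'$ and the transpositions of $w$ and $w'$. The term is the tensor product of its restrictions to the connected components. Conversely, monotone walks on disjoint sets have exactly one monotone interleaving. So \eqref{eq:moment} is the moment--cumulant formula, and $\kappa_b(Y')$ is the sum of the connected terms.

Fix $\tau$ and $\tau'$, with $c\le b$ orbits. A connected term has $|w|+|w'|\ge c-1$. There are at most $b^{2\ell}$ pairs of walks of total length $\ell$, and each operator in \eqref{eq:moment} has Frobenius norm $d^b$. These terms therefore contribute at most
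\[
d^{c-b}\sum_{\ell\ge c-1}(b^2/d)^\ell\le2b^{2(c-1)}d^{1-b}\le b^{2b}d^{1-b}.
\]
There are at most $b^{2b}$ pairs $(\tau,\tau')$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:atom}]
Let $y_0$ be the value of $Y$ when both bases are the standard basis. Its stabilizer contains $(P,P)$ for every monomial unitary $P$. No nonzero traceless matrix commutes with all such $P$. So the two representations that are adjoint in one factor and trivial in the other have no fixed vector.

Scalars act trivially on $\cE$, so Lemma~\ref{lem:dimension} applies to each factor of every representation that occurs. Since also $(d^2-1)^2\ge d^4/64$, we may take $\Delta=d^4/64$. For $3\le b\le K$, Lemma~\ref{lem:frob} gives
\[
\frac{\fro{\kappa_b(Y)}}{\sqrt\Delta}\le8(2b^4)^bd^{b/2-1}\le K^{5b}d^{b/2-1}\le(K^{15}\sqrt d)^{b-2}.
\]
Now apply Lemma~\ref{lem:orbit} with $\lambda=K^{15}\sqrt d$.
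\end{proof}

\section{Lower Bounds for Random Induced States}
Fix a multiple $K$ of four that exceeds a large absolute constant, and put $p=K/2$. Assume that
\[
K^{64}d^2\le s\le d^3 .
\]
In particular $d\ge K^{64}$, so Proposition~\ref{prop:atom} applies.

\begin{construction}[Quiet Planted State]\label{cons:state}
Sample a matrix $W'$ as follows.
\begin{enumerate}
\item Apply Corollary~\ref{cor:sums} to the matrix $Y$ in \eqref{eq:atom}, with $\Lambda=K^{17}\sqrt d$ and $N_0=s/(16d)$. This gives $S,R\in\cE$ with $\fl{\kappa_b(R)}\le\theta^b$ for $2\le b\le K$, where $\theta=K^{28}d/\sqrt s$.
\item Let $J$ be an independent standard Gaussian in the orthogonal complement of $\cE$ among Hermitian matrices. Then $H=S+R+J$ is a $K$-quiet Hermitian matrix.
\item Sample $\Gamma$ independently as in Fact~\ref{fact:bartlett}, and let $W'=\Psi(\Gamma,H)$.
\end{enumerate}
\end{construction}

The matrix $W'$ is positive definite, so $\rho'=W'/\Tr W'$ is a state.

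\begin{proposition}\label{prop:planted}
With probability at least $1-2^{1-K/2}$, both of the following hold.
\begin{itemize}
\item We have $\dist(\rho')\le K^{31}d^2/s$.
\item If in addition $K\ge4\log d$ and $s\ge K^{31}d^{5/2}$, then $\rho'$ is separable.
\end{itemize}
\end{proposition}

\subsection{Absorbing the Correction}
Write a Hermitian matrix as $F=\sum_{a,a'}e_ae_{a'}^*\otimes F_{aa'}$ with $d\times d$ blocks $F_{aa'}$. Define the norm
\[
\beta(F)=\max_a\sum_{a'}\norm{F_{aa'}} .
\]
The next lemma follows the block decomposition of Gurvits and Barnum \cite{GB02}. We call any nonnegative multiple of a separable state separable.

\begin{lemma}\label{lem:blocks}
The matrix $\beta(F)I+F$ is separable.
\end{lemma}
\begin{proof}
For $a<a'$, consider
\[
\norm{F_{aa'}}(e_ae_a^*+e_{a'}e_{a'}^*)\otimes I+e_ae_{a'}^*\otimes F_{aa'}+e_{a'}e_a^*\otimes F_{aa'}^* .
\]
Suppose first that $F_{aa'}$ is a unitary with spectral decomposition $\sum_j\omega_jv_jv_j^*$. Then this matrix equals $\sum_ju_ju_j^*\otimes v_jv_j^*$ with $u_j=\omega_je_a+e_{a'}$. Every contraction is a convex combination of unitaries, so the matrix is separable in general. Subtracting all these matrices from $\beta(F)I+F$ leaves a block diagonal matrix with positive semidefinite blocks, which is also separable.
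\end{proof}

We now bound the error of the linear approximation to $\Psi$. Let $Q=\Psi(\Gamma,H)-sI-\sqrt s\,H$.

\begin{lemma}\label{lem:quadratic}
In Construction~\ref{cons:state}, the $L^p$ norms of $\fro Q$ and $\beta(Q)$ are at most $Cp^2d^3$ and $Cp^2d^{5/2+2/p}$, respectively.
\end{lemma}
\begin{proof}
First suppose that $H$ is a true standard Gaussian. With $\Xi=\Gamma-\sqrt s\,I$, we have
\[
Q=(\Gamma^2-sI)-\sqrt s\,\mathrm{diag}(H)+L\Xi+\Xi L^*+LL^* .
\]
We use two standard estimates. A centered Gamma variable of shape at most $s$ has $L^{2p}$ norm $O(p\sqrt s)$. The operator norm of an $m\times m$ Gaussian matrix has $L^{2p}$ norm $O(p\sqrt m)$.

The mean of each $\Gamma_{ii}^2$ is within $d^2$ of $s$. Taking a maximum over $d^2$ entries costs a factor $d^{1/p}\le\sqrt d$ in $L^{2p}$, and $\sqrt s\le d^{3/2}$. So $\norm{\Gamma^2-sI}$ and $\sqrt s\,\norm{\mathrm{diag}(H)}$ are $O(pd^2)$ in $L^{2p}$. It follows that $\norm\Xi\le\norm{\Gamma^2-sI}/\sqrt s$ is $O(pd)$ in $L^{2p}$. The same bound holds for $\norm L$ by Jensen's inequality, because $L$ is a conditional expectation of a full Gaussian matrix. Hence $\norm Q$ is $O(p^2d^2)$ in $L^p$. This bounds the diagonal blocks of $Q$, and shows that $\fro Q\le d\norm Q$ is $O(p^2d^3)$ in $L^p$.

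Let a single subscript $a$ denote the $a$-th group of $d$ rows. For $a>a'$, triangularity gives
\[
Q_{aa'}=L_a\,\big((L+\Xi)_{a'}\big)^* .
\]
The two factors are independent, and the second has $d$ columns. Condition on the second factor, and use Jensen's inequality to replace $L_a$ by a full Gaussian matrix. The product then has the law of a $d\times d$ Gaussian matrix times a fixed matrix of norm $\norm{(L+\Xi)_{a'}}$. So $\norm{Q_{aa'}}$ is $O(p^2d^{3/2})$ in $L^p$.

Now let $H$ be as in Construction~\ref{cons:state}; it is $K$-matching. For fixed $\Gamma$, both $\fro Q^p$ and $\Tr(Q_{aa'}Q_{aa'}^*)^{p/2}$ are polynomials of degree at most $2p=K$ in $H$. Their expectations are thus the same as in the Gaussian case. So the Frobenius bound is unchanged, and the bound on each block loses a factor of at most $d^{1/p}$. Summing over $a'$ and taking the maximum over $a$, which costs another factor $d^{1/p}$, gives the bound on $\beta(Q)$.
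\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planted}]
Write
\begin{equation}\label{eq:split}
W'=\Big(\frac s2I+\sqrt s\,S\Big)+\Big(\frac s2I+F\Big),\qquad F=\sqrt s\,(R+J)+Q .
\end{equation}
By \eqref{eq:atom}, the matrix $S+(\alpha\sqrt N/d)I$ is separable. Since $\alpha\sqrt N/d\le2\sqrt{dN_0}=\sqrt s/2$, the first summand of \eqref{eq:split} is always separable.

We bound $F$ in $L^p$, one term at a time. By Lemma~\ref{lem:khintchine}, $\sqrt s\,\fro R$ has $L^p$ norm at most $\sqrt s\,p\theta d^2\le K^{29}d^3$. Next, an orthonormal basis $(O_i)$ of all Hermitian matrices satisfies $\sum_iO_iBO_i=(\Tr B)I$ for every matrix $B$. So the blocks $B_i=(O_i)_{aa'}$ satisfy $\sum_iB_iB_i^*=\sum_iB_i^*B_i=dI$. Lemma~\ref{lem:khintchine} then bounds the $L^p$ norm of $\norm{R_{aa'}}$ by $d^{1/p}p\theta\sqrt d$. Consequently $\sqrt s\,\beta(R)$ has $L^p$ norm at most $K^{29}d^{5/2+2/p}$.

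We can write $J=A\otimes I+I\otimes B$ with $\Tr B=0$. Then $\beta(J)\le\sqrt d\,\fro A+\fro B\le2\fro J$. Since $J$ lies in a space of dimension less than $2d^2$, both $\sqrt s\,\fro J$ and $\sqrt s\,\beta(J)$ are $O(pd^{5/2})$ in $L^p$.

Combine these bounds with Lemma~\ref{lem:quadratic}. By Markov's inequality, with probability at least $1-2^{1-p}$,
\[
\fro F\le2K^{30}d^3\qquad\text{and}\qquad\beta(F)\le2K^{30}d^{5/2+4/K}.
\]
Assume this event. Then $|\Tr F|/d^2\le\fro F/d\le s/2$. Let $F_0$ be the traceless part of $F$. By \eqref{eq:split}, the matrix $W'-F_0$ is separable. Its trace equals $\Tr W'$, which is at least $sd^2/2$. Hence
\[
\dist(\rho')\le\frac{d\,\fro{F}}{sd^2/2}\le K^{31}\frac{d^2}s .
\]
Under the additional assumptions we have $\beta(F)\le4K^{30}d^{5/2}\le s/2$. By Lemma~\ref{lem:blocks}, the second summand of \eqref{eq:split} is then separable as well.
\end{proof}

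\subsection{From the Planted State to Lower Bounds}
\begin{proof}[Proof of Theorems~\ref{thm:detect} and~\ref{thm:distance}]
Let $K$ be the least admissible multiple of four with $K\ge\max\{20D,(4D/\varepsilon)^{C_0}\}$. For Theorem~\ref{thm:detect}, require also that $K\ge4\log d$, and set $\delta=0$. If the constant $C$ in the theorems is large enough, Proposition~\ref{prop:planted} gives in both cases
\begin{equation}\label{eq:fail}
\Prob[\rho'\notin\Sep_\delta]\le2^{1-K/2}.
\end{equation}

\emph{Witnesses.} Let $f$ be a $\delta$-witness of degree at most $D$. By multiplying its homogeneous parts by powers of the trace, we may assume that it is homogeneous of degree $D$. For fixed $\Gamma$, the polynomial $H\mapsto f(\Psi(\Gamma,H))$ has degree at most $2D$. Apply Fact~\ref{fact:KM} with error $\varepsilon/2$, and average over $\Gamma$. By Fact~\ref{fact:bartlett} and \eqref{eq:fail},
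\[
\Prob[f(\rho)<0]\le\Prob[f(\rho')<0]+\varepsilon/2\le2^{1-K/2}+\varepsilon/2\le\varepsilon .
\]

\emph{Moments.} Suppose that $\E[\rho^{\otimes D}]$ is not in the compact convex hull of $\{\tau^{\otimes D}:\tau\in\Sep_\delta\}$. All these operators have trace one. So separation gives a homogeneous $\delta$-witness $f$ of degree $D$ with $\E f(\rho)<0$. Since $\Tr W$ is independent of $\rho$, we also have $\E f(W)<0$.

As $K\ge8D$, the variable $\xi=f(W')$ has the same first four moments as $f(W)$. The latter is a polynomial of degree $2D$ in Gaussians. Hypercontractivity \cite[Chapters 9 and 11]{OD14} gives $\E\xi^4\le81^D(\E\xi^2)^2$, and H\"older's inequality then gives $\E|\xi|\ge9^{-D}(\E\xi^2)^{1/2}$. Since $\E\xi<0$, the negative part of $\xi$ has mean at least $\E|\xi|/2$. By the Cauchy--Schwarz inequality,
\[
\Prob[\xi<0]\ge\tfrac14\,81^{-D}>2^{1-10D}\ge2^{1-K/2}.
\]
But $\xi<0$ implies $\rho'\notin\Sep_\delta$, so this contradicts \eqref{eq:fail}.
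\end{proof}

\section{Lower Bounds for Random Order-3 Tensors}
Regard $\mathcal V=(\C^n)^{\otimes3}$ as a real Euclidean space of dimension $2n^3$. It is irreducible under $U(n)^3$. Let $(x_a),(y_a),(z_a)$ be independent Haar bases of $\C^n$, and define
\[
Y'=\sum_{a=1}^nx_a\otimes y_a\otimes z_a,\qquad Y=\sqrt2\,n\,Y' .
\]
Then $\fro Y^2=2n^3$, so $Y$ is isotropic.

\begin{proposition}\label{prop:ghz}
If $K\ge16$ and $n\ge2K^2$, then $\fl{\kappa_b(Y)}\le(K^{17}n^{1/4})^{b-2}$ for $3\le b\le K$.
\end{proposition}
\begin{proof}
We first bound the Frobenius norm. Use the isometry $v\mapsto(v,\bar v)/\sqrt2$ to identify the complexification of $\mathcal V$ with $\mathcal V\oplus\overline{\mathcal V}$. Then $\kappa_b(Y')$ has $2^b$ orthogonal components. Each is $2^{-b/2}$ times a joint cumulant of copies of $Y'$ and $\overline{Y'}$. By phase invariance, a component vanishes unless it has $j=b/2$ copies of each.

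By Fact~\ref{fact:wg}, the corresponding joint moment is
\[
n^{-3j}\sum_{\tau_1,\tau_2,\tau_3}\ \sum_{w_1,w_2,w_3}n^{\,c}\,(-1/n)^{|w_1|+|w_2|+|w_3|}\bigotimes_{i=1}^3P_{w_i}P_{\tau_i}.
\]
Here the $\tau_i$ are matchings between the copies of $\overline{Y'}$ and the copies of $Y'$, and $c$ is the number of components of their union. The walks act on the copies of $Y'$. As in Lemma~\ref{lem:frob}, the terms factor over the components of the graph formed by the matchings and the transpositions. So the cumulant is the sum of the connected terms, whose walks have total length at least $c-1$.

There are at most $b^{2b}$ triples of matchings and at most $b^{2\ell}$ triples of walks of total length $\ell$. Each operator has Frobenius norm $n^{3j/2}$. The same geometric series as in Lemma~\ref{lem:frob} gives
\[
\fro{\kappa_b(Y')}\le b^{4b}n^{1-3b/4}.
\]

Next we show that Lemma~\ref{lem:orbit} applies with $\Delta=n^3$. In any irreducible constituent of a tensor power of order at most $K$, the three highest weights have the same sum $q$, and $|q|\le K<n$. If $q\ne0$, none of the three weights is constant. Each then has at least $n$ distinct permutations, so the dimension is at least $n^3$.

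If $q=0$, Lemma~\ref{lem:dimension} shows that a nontrivial constituent has dimension at least $n^4/64\ge n^3$, unless it is adjoint in one factor and trivial in the other two. The projection of the stabilizer of $\sum_ae_a^{\otimes3}$ to each factor contains all monomial unitaries. So these exceptional constituents have no fixed vector.

Finally, $\fro{\kappa_b(Y)}/\sqrt\Delta\le(\sqrt2\,b^4)^bn^{(b-2)/4}\le(K^{15}n^{1/4})^{b-2}$, and Lemma~\ref{lem:orbit} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let $K=\max\{16,\lceil(2D/\varepsilon)^{C_0}\rceil\}$. For large $C$ we have $K^{64}n^{3/2}\le r\le n^2$, so Proposition~\ref{prop:ghz} applies. Use Corollary~\ref{cor:sums} with $\Lambda=K^{17}n^{1/4}$ and $N_0=r/(4n)$. The real part $T'$ of $S+R$ is $K$-quiet in $(\R^n)^{\otimes3}$.

The real part of a complex rank-one tensor is a sum of four real rank-one tensors, none of larger norm. So the real part of $S$ is a sum of $4nN\le r$ rank-one terms, each of norm at most $\sqrt2\,n/\sqrt N$. Their norms sum to at most $4\sqrt2\,n^2\sqrt N\le3\sqrt{rn^3}$.

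The covariance of $R$ has norm at most $\theta^2$, where $\theta=2K^{27}n^{3/4}/\sqrt r$. By Markov's inequality, $\fro R\le K\theta n^{3/2}$ except with probability $2/K^2\le\varepsilon/2$. For large $C$ we have $K\theta\le\delta$. Hence $T'\in\cK(r,\delta)$, and so $f(T')\ge0$, with probability at least $1-\varepsilon/2$. Fact~\ref{fact:KM} with error $\varepsilon/2$ now gives $\Prob[f(T)<0]\le\varepsilon$.
\end{proof}

\appendix
\section{The True Distance and a Matching Witness}\label{app:upper}
We record two standard arguments, which show that the exponent in Theorem~\ref{thm:distance} is optimal.

\paragraph{The True Distance.}
Let $d^2\le s=o(d^3)$ and $X=\rho-I/d^2$. A second moment calculation gives $\fro X=(1+o(1))/\sqrt s$ with high probability. For a fixed unit product vector $v$, the variable $v^*Wv$ has law $\mathrm{Gamma}(s,1)$. Bernstein's inequality and a union bound over a $1/4$-net of each sphere give $|v^*Wv-s|=O(\sqrt{sd})$ for all such $v$, with high probability. Hence
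\[
h:=\max_{\sigma\in\Sep}\Tr(X\sigma)=O(d^{-3/2}s^{-1/2})=o(1/s).
\]
For separable $\sigma$, taking the inner product with $X$ gives $\fro{\rho-\sigma}\ge\fro X-h/\fro X$. The choice $\sigma=I/d^2$ gives $\fro{\rho-\sigma}=\fro X$. So $\dist(\rho)=(1+o(1))\,d/\sqrt s$.

\paragraph{A Witness at $s=d^2$.}
Let $\tau^{\mathrm{pt}}$ denote the partial transpose of $\tau$. For $s=d^2$, the moments of the empirical spectral distribution of $d^2\rho^{\mathrm{pt}}$ converge in probability to those of the semicircle law on $[-1,3]$ \cite{Aub12}. Choose a polynomial $g$ with $g(x)\ge\min\{x,0\}$ on $\R$ whose mean under this law is negative, say $-2\delta$. To find one, approximate $\min\{x,0\}$ from above on $[-5,5]$, and add a large even power of $x/4$. Define
\[
f(\tau)=d^{-2}\Tr g(d^2\tau^{\mathrm{pt}})+\delta .
\]
If $\sigma$ is separable, then $\sigma^{\mathrm{pt}}\succeq0$. So the negative eigenvalues of $\tau^{\mathrm{pt}}$ have total absolute value at most $d\,\fro{\tau^{\mathrm{pt}}-\sigma^{\mathrm{pt}}}=d\,\fro{\tau-\sigma}$. Thus $f$ is a $\delta$-witness. Its degree and $\delta>0$ are absolute constants, and $f(\rho)\to-\delta$ in probability.
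\end{document}
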